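\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{coro}{Corollary}
\newcommand{\E}{\mathbb E}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\opt}{\operatorname{opt}}
\newcommand{\cA}{\mathcal A}
\newcommand{\cC}{\mathcal C}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cH}{\mathcal H}
\newcommand{\cL}{\mathcal L}

\begin{document}
\title{Hardness and Rounding Results for Operator--Valued Multilinear Optimization and Three--Player Entangled Games}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the maximization of a degree--$d$ multilinear form whose variables are Hermitian contractions, which amounts to computing the entangled bias of a $d$--player XOR game. For every $d\ge3$ and $\epsilon>0$, we prove that it is NP--hard to distinguish games of classical bias at least $1-\epsilon$ from games of entangled bias at most $\epsilon$. This was announced in 2013, but the proof was retracted in 2020. We derive it from a rounding theorem: in a symmetric state of three systems, a single measurement of one system predicts every observable of another, with mean square error at most a constant times the disagreement between two copies of that observable. It follows that the three--player version of an arbitrary two--player game, due to Kempe et al., has an entangled rejection probability within a factor of $6$ of the classical one. The previous bound for general games deteriorated polynomially with the number of questions. We also obtain a quantum de Finetti theorem for product observables with the optimal rate $O(1/\sqrt k)$ and no dependence on the dimension.

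\medskip
\noindent{\bf Keywords:} Multilinear Optimization; Entangled Games; Hardness of Approximation; de Finetti Theorems

\medskip
\noindent{\bf Mathematics Subject Classification:} 15A69, 68Q17, 81P40
\end{abstract}

\section{Introduction}
Maximizing a multilinear form over $L_\infty$--balls is a basic problem in approximation algorithms \cite{Has01,KN08,HS12}. In quantum information it appears with matrices in place of scalars. Given a real tensor $\cA=(a_{i_1\cdots i_d})$, one asks for
\begin{equation}\label{eq:qml}
\opt^*(\cA)=\sup\Big\|\sum_{i_1,\ldots,i_d}a_{i_1\cdots i_d}\,X^1_{i_1}\otimes\cdots\otimes X^d_{i_d}\Big\|,
\end{equation}
where the $X^j_i$ range over Hermitian matrices of any size and of norm at most $1$. This is the entangled bias of an XOR game. For $d=2$, it is given by a semidefinite program \cite{CHTW04}. For $d\ge3$, it can exceed its scalar counterpart by an unbounded factor \cite{PG08}, so classical hardness results do not carry over automatically.

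Kempe et al.~\cite{KKMTV11} proposed a general way to carry them over: add a third player and check that two players answer the same question in the same way. Their analysis loses a polynomial in the number of questions. It therefore gives NP--hardness only for an inverse polynomial gap, and they left the constant gap open. Later work turned to games with algebraic structure. Ito and Vidick \cite{IV12} used a multilinearity test to prove ${\sf NEXP}\subseteq{\sf MIP}^*$. Vidick \cite{V16} used a low--degree test to claim that Problem (\ref{eq:qml}) is NP--hard to approximate within any constant factor, but an error in the analysis of that test invalidated the proof \cite{V20}. A weaker substitute \cite{JNVWY20a} suffices to show that constant--gap entangled games are undecidable \cite{JNVWY20b}; see also \cite{CCT26} for games with binary answers. To our knowledge, however, these methods do not yield a polynomial--time reduction from NP to explicitly given games with a constant gap (cf.~\cite{NN24}), and they say nothing about the three--player version of an arbitrary game. De Finetti theorems offer another route, but the known ones depend on the dimension \cite{BCY11,JWX26} or require the questions to be independent \cite{BH17}. One is thus led back to the original question: Does a third player suffice to make every classical game sound against entanglement?

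In this paper, we show that it does. If $G'$ is the three--player version of $G$, then the classical value $\omega$ and the entangled value $\omega^*$ satisfy
$$ \tfrac16\,(1-\omega(G))\le 1-\omega^*(G')\le 1-\omega(G), $$
whatever the numbers of questions and answers (Theorem \ref{thm:immune}). We then prove the hardness result announced in \cite{V16}, for every $d\ge3$ and even for super--symmetric tensors (Theorem \ref{thm:hard}). Its only complexity--theoretic input is the PCP theorem. Along the way, we show that every $k$--extendible state agrees with a separable state to within $8/\sqrt k$ on all product observables of unit variance (Theorem \ref{thm:definetti}).

Our approach has two points in common with the work of Hou and So \cite{HS12} on the scalar problem. The first is to transfer hardness by tensor symmetrization \cite{RvL11}. We follow them in applying it to the objective, which extends our hardness result to super--symmetric tensors. We also symmetrize the players' state, which is itself a tensor of order three. The second is to treat two modes by Hilbert space geometry and the remaining ones by recursion. In our setting, two modes of a symmetric state define a self--adjoint operator, whose eigenvalues measure how well an observable is copied. The third mode turns this operator into a map from one system to two, which we compose with itself along a binary tree. After $t$ levels, an eigenvector with eigenvalue $\lambda$ has been damped by $\lambda^t$ but copied $2^t$ times. If $2\lambda^2>1$, it can be recovered by averaging over the leaves, however noisy the measurement at each leaf. Hence one fixed measurement recovers all such eigenvectors at once.

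The threshold $2\lambda^2>1$ and the second moment computation behind it are those of Kesten and Stigum \cite{KS66}; see \cite{MP03}. The map attached to a state is standard \cite{Petz88,Beigi13}, and so is the principle that making very many copies is equivalent to measuring \cite{BA06}. Our contribution is to combine them, so that three copies do the work of arbitrarily many.

Section \ref{sec:prelim} fixes notation. Section \ref{sec:round} proves the rounding and de Finetti theorems, Section \ref{sec:games} applies them to three--player games, and Section \ref{sec:hard} establishes the hardness of Problem (\ref{eq:qml}). We close with some remarks in Section \ref{sec:concl}.

\section{Preliminaries}\label{sec:prelim}
All Hilbert spaces are finite--dimensional. A \emph{state} is a positive semidefinite (psd) matrix $\rho$ of trace one, and we write $\langle X\rangle_\rho=\Tr(\rho X)$ and $\Var_\rho(X)=\langle X^2\rangle_\rho-\langle X\rangle_\rho^2$. Operators are extended by the identity to the remaining tensor factors. A \emph{measurement} is a finite family of psd matrices summing to $I$. A state on $\cH^{\otimes3}$ is \emph{symmetric} if it is invariant under permutations of the factors. A state on two systems is \emph{separable} if it is a mixture of product states. It is \emph{$k$--extendible} if it is the marginal on $AB_1$ of a state on $AB_1\cdots B_k$ that is invariant under permutations of the $B_i$.

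In a \emph{game} $G$, a verifier sends random questions to the players and accepts or rejects their answers. The value $\omega(G)$ is the largest acceptance probability when each answer depends only on the player's question and on shared randomness. The value $\omega^*(G)$ is the supremum when the players instead measure their parts of a shared state.

Let $\opt(\cA)$ be the value of (\ref{eq:qml}) with scalar variables in $[-1,1]$, and let $\|\cA\|_1$ be the sum of the absolute values of the entries. If $\|\cA\|_1=1$, then $\cA$ defines an \emph{XOR game}. The questions $(i_1,\ldots,i_d)$ are asked with probability $|a_{i_1\cdots i_d}|$, and the product of the $\pm1$ answers must equal the sign of that entry. Its values are $(1+\opt(\cA))/2$ and $(1+\opt^*(\cA))/2$.

The \emph{symmetrization} $\mathrm{sym}(\cA)$ is the super--symmetric tensor indexed by the disjoint union of the $d$ index sets of $\cA$. Its block $(\chi_1,\ldots,\chi_d)$ is the corresponding transpose of $\cA$ if $\chi$ is a permutation, and is zero otherwise \cite{RvL11,HS12}. The same construction applies to a strategy on $\cH_1\otimes\cH_2\otimes\cH_3$ (cf.~\cite{KKMTV11}). Put $\cH=\cH_1\oplus\cH_2\oplus\cH_3$. For each permutation $\chi$, place the correspondingly permuted state in the block $\cH_{\chi_1}\otimes\cH_{\chi_2}\otimes\cH_{\chi_3}$ with weight $1/6$. On each copy of $\cH$, use the direct sum of the three players' measurements. The new state is symmetric, and the new strategy behaves like the old one with the players permuted at random.

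A \emph{Label Cover} instance $\cL$ consists of a distribution $\mu$ on pairs $(u,v)$ and of maps $\pi_{uv}:[R]\to[L]$. It is the two--player game in which the answers $b$ to $u$ and $a$ to $v$ must satisfy $\pi_{uv}(b)=a$. By the PCP theorem \cite{ALMSS98}, there is a $\gamma_0>0$ such that it is NP--hard to distinguish $\omega(\cL)=1$ from $\omega(\cL)\le1-\gamma_0$, with $R=7$ and $L=2$.

\section{Rounding Symmetric States via Recursion}\label{sec:round}
\subsection{Base Case: Three Systems}
All our results rest on the following theorem. Note that the measurement does not depend on $Z$.

\begin{thm}\label{thm:round}
Let $\rho$ be a symmetric state on $\cH^{\otimes3}$ and let $\eta>0$. There is a measurement $\{E_w\}$ on the first system with the following property. If $p_w$ is the probability of outcome $w$ and $\sigma_w$ is the resulting state of the second system, then every Hermitian $Z$ on $\cH$ satisfies
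\begin{equation}\label{eq:round}
\sum_w p_w\Var_{\sigma_w}(Z)\le\frac52\left\langle(Z\otimes I-I\otimes Z)^2\right\rangle_\rho+\eta\|Z\|^2.
\end{equation}
\end{thm}

The left--hand side of (\ref{eq:round}) is the minimum over real functions $h$ of
\begin{equation}\label{eq:mse}
\sum_w\left\langle E_w\otimes(Z-h(w)I)^2\right\rangle_\rho .
\end{equation}
Let $\rho'$ be the mixture of $\rho$ with weight $1-\theta$ and the maximally mixed state with weight $\theta$. Since $\rho\preceq\rho'/(1-\theta)$, the theorem for $\rho'$ with small $\theta$ implies the theorem for $\rho$. We may therefore assume that the one--system marginal $\sigma$ of $\rho$ is invertible. The proof has two steps.

\medskip\noindent{\bf Step 1: From the state to a copying map.}
Equip the Hermitian matrices on $\cH$ with the inner product $(X,Z)=\Tr(\sigma^{1/2}X\sigma^{1/2}Z)$. By the Cauchy--Schwarz inequality, $(Z,Z)\le\Tr(\sigma Z^2)$. For $Y$ on $\cH^{\otimes2}$ and $Z$ on $\cH$, define
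$$ \cC(Y)=\sigma^{-1/2}\Tr_{23}\big[\rho\,(I\otimes Y)\big]\sigma^{-1/2},\qquad \cE(Z)=\cC(Z\otimes I)=\cC(I\otimes Z). $$

\begin{prop}\label{prop:map}
The following hold:
\begin{enumerate}
\item[(a)] Every tensor power of $\cC$ is unital and maps psd matrices to psd matrices.
\item[(b)] For Hermitian $X$ and $Z$, we have $\Tr(\sigma\cE(Z))=\Tr(\sigma Z)$ and
$$ \Tr\big(\sigma\,\cC(X\otimes Z)\big)=\langle X\otimes Z\rangle_\rho=(X,\cE(Z)). $$
\item[(c)] The map $\cE$ is self--adjoint for $(\cdot,\cdot)$, with eigenvalues in $[-1,1]$.
\end{enumerate}
\end{prop}
\begin{proof}
Clearly $\cC(I)=I$. For a vector $\psi=\sum_i e_i\otimes Ke_i$ with $K:\cH\to\cH^{\otimes2}$, we have $\Tr_{23}[\psi\psi^*(I\otimes Y)]=(K^*YK)^T$. Hence $\cC$ is a completely positive map followed by the transpose. A tensor power of $\cC$ is then a completely positive map followed by the transpose on \emph{all} factors, and so it preserves positivity. This proves (a).

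Part (b) follows from the definitions, because all two--system marginals of $\rho$ coincide. As $\langle X\otimes Z\rangle_\rho$ is symmetric in $X$ and $Z$, the map $\cE$ is self--adjoint. Being unital and positive, it does not increase the operator norm of a Hermitian matrix, which gives (c).
\end{proof}

\noindent{\bf Step 2: Measuring the leaves of a tree.}
Let $Z_1,Z_2,\ldots$ be an orthonormal basis of Hermitian eigenvectors of $\cE$, with eigenvalues $\lambda_1,\lambda_2,\ldots$, and put $J=\{j:\lambda_j>1/\sqrt2\}$. Fix a measurement $\{F_z\}$ whose elements span the Hermitian matrices, and real functions $f_j$ with $\sum_zf_j(z)F_z=Z_j$. For $t\ge1$, let
$$ \cC_t=\cC\circ\cC^{\otimes2}\circ\cdots\circ\cC^{\otimes2^{t-1}}. $$
We index the $2^t$ input factors of $\cC_t$ by the leaves of a binary tree of depth $t$. For $w=(z_1,\ldots,z_{2^t})$ and $j\in J$, define
$$ E_w=\cC_t(F_{z_1}\otimes\cdots\otimes F_{z_{2^t}}),\qquad h_j(w)=(2\lambda_j)^{-t}\sum_{\ell=1}^{2^t}f_j(z_\ell). $$
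By Proposition \ref{prop:map}(a), $\{E_w\}$ is a measurement on $\cH$. Its outcome probabilities are $p_w=\Tr(\sigma E_w)$.

\begin{prop}\label{prop:census}
For $j,l\in J$, we have $\sum_wh_j(w)E_w=Z_j$ and
$$ \lim_{t\to\infty}\sum_wp_wh_j(w)h_l(w)=\delta_{jl}\,\frac{\lambda_j}{2\lambda_j^2-1}. $$
\end{prop}
\begin{proof}
If $Z$ is placed at one leaf and $I$ at the others, then $\cC_t$ returns $\cE^t(Z)$. This gives the first claim.

For the second, expand $h_jh_l$ as a sum over ordered pairs of leaves. Each of the $2^t$ pairs of equal leaves contributes
$$ (4\lambda_j\lambda_l)^{-t}\sum_zf_j(z)f_l(z)\Tr(\sigma F_z). $$
Their total is $O((2\lambda_j\lambda_l)^{-t})$, which tends to $0$ because $2\lambda_j\lambda_l>1$.

Now consider two distinct leaves whose last common ancestor has depth $s\in\{0,\ldots,t-1\}$. There are $4^t2^{-s-1}$ such ordered pairs. Up to the order of the two factors, placing $Z_j$ and $Z_l$ at these leaves and applying $\cC_t$ gives
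$$ \cE^s\Big(\cC\big(\cE^{t-s-1}(Z_j)\otimes\cE^{t-s-1}(Z_l)\big)\Big). $$
By Proposition \ref{prop:map}(b), its expectation in $\sigma$ is $\delta_{jl}\lambda_j^{2(t-s)-1}$. The distinct pairs thus contribute $\delta_{jl}\sum_{s<t}2^{-s-1}\lambda_j^{-2s-1}$, which converges to the stated limit.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:round}]
Write $Z=\sum_jc_jZ_j$ and use $h=\sum_{j\in J}(2\lambda_j^2-1)c_jh_j$ in (\ref{eq:mse}). Put $g_j=\lambda_j(2\lambda_j^2-1)$ for $j\in J$ and $g_j=0$ otherwise. By Propositions \ref{prop:map}(b) and \ref{prop:census}, the quantity (\ref{eq:mse}) equals
$$ \Tr(\sigma Z^2)-2\sum_jg_jc_j^2+\sum_wp_wh(w)^2=\Tr(\sigma Z^2)-\sum_jg_jc_j^2+o(1)\|Z\|^2, $$
where $o(1)\to0$ as $t\to\infty$, uniformly in $Z$.

We claim that $1-g_j\le5(1-\lambda_j)$ for all $j$. For $j\in J$, this holds because $1-g_j=(1-\lambda_j)(1+2\lambda_j+2\lambda_j^2)$. For $j\notin J$, it holds because $1-\lambda_j>1/5$. Since $\Delta=\Tr(\sigma Z^2)-\sum_jc_j^2$ is non--negative, we obtain
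$$ \Tr(\sigma Z^2)-\sum_jg_jc_j^2\le5\Big(\Delta+\sum_j(1-\lambda_j)c_j^2\Big)=5\Big(\Tr(\sigma Z^2)-\langle Z\otimes Z\rangle_\rho\Big). $$
The last expression is the first term on the right--hand side of (\ref{eq:round}). Taking $t$ large completes the proof.
\end{proof}

\subsection{General Case: Extendible States}
With more systems, we can make the right--hand side of (\ref{eq:round}) small by averaging.

\begin{thm}\label{thm:definetti}
For every $k$--extendible state $\rho$, there is a separable state $\tau$ such that all Hermitian $X$ on the first system and $Y$ on the second satisfy
$$ \big|\langle X\otimes Y\rangle_\rho-\langle X\otimes Y\rangle_\tau\big|\le\frac8{\sqrt k}\sqrt{\Var_\rho(X)\Var_\rho(Y)}. $$
\end{thm}
\begin{proof}
For $k\le2$, take the product of the marginals. Otherwise, let $m=\lfloor k/3\rfloor\ge k/5$ and form three disjoint groups of $m$ of the systems $B_i$. Their joint state is symmetric. Let $\bar Y_r$ be the average of the copies of $Y$ in group $r$. In the extension of $\rho$, we have
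$$ \big\langle(\bar Y_1-\bar Y_2)^2\big\rangle=\frac2m\big(\langle Y^2\rangle-\langle Y\otimes Y\rangle\big)\le\frac4m\Var_\rho(Y). $$
Measure the first group as in Theorem \ref{thm:round}. The expected conditional variance of $\bar Y_2$ is then at most $10\Var_\rho(Y)/m+\eta\|Y\|^2$.

Let $\alpha_w$ and $\beta_w$ be the conditional states of $A$ and of one system in the second group, and put $\tau=\sum_wp_w\,\alpha_w\otimes\beta_w$. Then $\langle X\otimes Y\rangle_\rho-\langle X\otimes Y\rangle_\tau$ is the expected conditional covariance of $X$ and $\bar Y_2$. By the Cauchy--Schwarz inequality, its square is at most
$$ \Var_\rho(X)\left(50\Var_\rho(Y)/k+\eta\|Y\|^2\right). $$
Let $\eta\to0$ and use the compactness of the set of separable states.
\end{proof}

\noindent{\bf Remark.} The constant $8$ cannot be replaced by $1/4$, for any $k$. Consider the marginal on $AB_1$ of $(|0\rangle|0\cdots0\rangle+|1\rangle|W\rangle)/\sqrt2$, where $|W\rangle$ is the uniform superposition of the $k$--bit strings of weight one. Suppose that $\tau$ achieves the constant $1/4$. Testing with $|0\rangle\langle0|\otimes|1\rangle\langle1|$ gives $\tau_{01,01}\le1/(4\sqrt8\,k)$. Testing with the Pauli products $\sigma_x\otimes\sigma_x$ and $\sigma_y\otimes\sigma_y$ gives $|\tau_{00,11}|\ge3/(8\sqrt k)$. This contradicts the inequality $|\tau_{00,11}|^2\le\tau_{01,01}\tau_{10,10}$, which holds for separable states.

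\medskip
The next corollary places no restriction on the distribution of the questions.

\begin{coro}
Let $G$ be a two--player game in which the second player has $L$ possible answers. Every strategy that uses a $k$--extendible state wins with probability at most $\omega(G)+4\sqrt{L/k}$. If $G$ is a Label Cover instance, then the bound is $\omega(G)+8/\sqrt k$.
\end{coro}
\begin{proof}
For fixed questions, the winning probability is $\sum_a\langle X_a\otimes Y_a\rangle_\rho$, where $\{Y_a\}$ is the second player's measurement and $0\preceq X_a\preceq I$. Replacing $\rho$ by $\tau$ gives a classical strategy. Now apply Theorem \ref{thm:definetti} to each term, with $\Var_\rho(X_a)\le1/4$ and $\Var_\rho(Y_a)\le\langle Y_a\rangle_\rho$. For Label Cover, we also have $\sum_aX_a\preceq I$, and we use $\Var_\rho(X_a)\le\langle X_a\rangle_\rho$ instead. In both cases, the Cauchy--Schwarz inequality gives the bound.
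\end{proof}

\section{Three--Player Games and Their Classical Values}\label{sec:games}
Let $G$ be a two--player game with questions $(x,y)$, drawn from disjoint sets. Following \cite{KKMTV11}, we define a three--player game $G'$. The verifier orders the players at random, sends $x$ to the first, and sends $y$ to the other two. It accepts if the last two answers are equal and the first two are accepted in $G$.

\begin{thm}\label{thm:immune}
Every two--player game $G$ satisfies
$$ \tfrac16\,(1-\omega(G))\le1-\omega^*(G')\le1-\omega(G). $$
\end{thm}

To prove this, we first restate Theorem \ref{thm:round} in terms of answers.

\begin{prop}\label{prop:agree}
Let $\rho$ be a symmetric state on $\cH^{\otimes3}$, let $y$ be a random question, and let $\{Z_y^b\}_b$ be measurements with $\E_y\sum_b\langle Z_y^b\otimes Z_y^b\rangle_\rho\ge1-\epsilon$. For every $\eta>0$, there are a measurement $\{E_w\}$ and answers $b(y,w)$ such that
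$$ \E_y\sum_w\big\langle E_w\otimes Z_y^{b(y,w)}\big\rangle_\rho\ge1-5\epsilon-\eta. $$
\end{prop}
\begin{proof}
Put $P=\E_y\sum_b\langle Z_y^b\otimes Z_y^b\rangle_\rho$ and $Q=\E_y\sum_b\langle(Z_y^b)^2\rangle_\rho\le1$. Apply Theorem \ref{thm:round} with $\eta$ divided by the number of answers. Summing (\ref{eq:round}) over $b$ and averaging over $y$ gives
$$ \E_y\sum_wp_w\sum_b\langle Z_y^b\rangle_{\sigma_w}^2\ge Q-5(Q-P)-\eta\ge1-5\epsilon-\eta. $$
Let $b(y,w)$ maximize $\langle Z_y^b\rangle_{\sigma_w}$. The largest entry of a probability vector is at least the sum of the squares of its entries, and the claim follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:immune}]
The second inequality holds because all three players can follow one deterministic strategy for $G$.

For the first, take a strategy that wins $G'$ with probability $1-\epsilon$ and symmetrize it. Proposition \ref{prop:agree} applies to its measurements for the questions $y$. Measure the first system with $\{E_w\}$, ask the second system $y$, and ask the third system $x$. The last two answers are accepted in $G$ with probability at least $1-\epsilon$, and the answer to $y$ equals $b(y,w)$ with probability at least $1-5\epsilon-\eta$. Hence $b(y,w)$ and the answer to $x$ are accepted with probability at least $1-6\epsilon-\eta$.

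The outcome $w$ is independent of the questions. Given $w$, the distribution of the answer to $x$ depends only on $x$. We therefore have a classical strategy with shared randomness $w$. Letting $\eta\to0$ completes the proof.
\end{proof}

In Section \ref{sec:hard}, we need a variant in which the players have fixed roles. For a Label Cover instance $\cL$, let $\cL^\triangle$ be the following game. The verifier samples $v$, and then samples $u$ and $u'$ independently from $\mu$ conditioned on $v$. The players receive $v,u,u'$, and their answers $a,b,b'$ must satisfy $a=\pi_{uv}(b)=\pi_{u'v}(b')$.

\begin{prop}\label{prop:base}
We have $1-\omega(\cL)\le15\,(1-\omega^*(\cL^\triangle))$.
\end{prop}
\begin{proof}
Let the measurements $A_v,B_u,C_{u'}$ win with probability $1-\epsilon$. Put $\bar B_v^a=\E_{u|v}\sum_{b:\pi_{uv}(b)=a}B_u^b$ and define $\bar C_v^a$ in the same way. The measurements $A_v,\bar B_v,\bar C_v$ all agree with probability $1-\epsilon$. Symmetrize the state and apply Proposition \ref{prop:agree} to $Z_v^a=A_v^a\oplus\bar B_v^a\oplus\bar C_v^a$, obtaining answers $a(v,w)$.

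The second system lies in the block $\cH_2$ with probability $1/3$. Conditioned on this event, the outcome of $\bar B_v$ equals $a(v,w)$ with probability at least $1-15\epsilon-3\eta$. Now answer $v$ with $a(v,w)$, and answer $u$ by sampling the outcome of $B_u$ in the conditional state on $\cH_2$. This is a classical strategy for $\cL$ with the same success probability.
\end{proof}

\section{Hardness of Operator--Valued Multilinear Optimization}\label{sec:hard}
We now return to Problem (\ref{eq:qml}).

\begin{thm}\label{thm:hard}
Let $d\ge3$ and $\epsilon>0$ be fixed. Given a super--symmetric order--$d$ tensor $\cA$ with $\|\cA\|_1=1$, it is NP--hard to distinguish
$$ \opt(\cA)\ge1-\epsilon\qquad\text{from}\qquad\opt^*(\cA)\le\epsilon. $$
\end{thm}

In particular, the winning probability of a three--player entangled XOR game is NP--hard to approximate within a factor of $2-\epsilon$. This is best possible, since random answers win with probability $1/2$. The proof first amplifies the gap in Proposition \ref{prop:base} and then converts the resulting game into a tensor.

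\medskip\noindent{\bf Step 1: Amplification.}
We use the miss--match repetition of Feige and Kilian \cite{FK00}, which was analyzed for two entangled players in \cite{KV11}. Given $\cL$ and $m\ge2$, define a Label Cover instance $\cL_m$ as follows. Choose distinct positions $i_1,\ldots,i_m\in[m^2]$ uniformly at random, and independent pairs $(u_j,v_j)\sim\mu$ for $j=1,\ldots,m$.
\begin{itemize}
\item The question $U$ is a tuple of length $m^2$. It has $u_j$ in position $i_j$, and its other entries are drawn independently from the first marginal of $\mu$. It is answered by an element of $[R]^{m^2}$.
\item The question $V$ is the \emph{unordered} set $\{(i_j,v_j)\}_{j=1}^m$. It is answered by an element of $[L]$ for each of its members.
\end{itemize}
The map $\pi_{UV}$ applies $\pi_{u_jv_j}$ in position $i_j$. Clearly, $\omega(\cL)=1$ implies $\omega(\cL_m)=1$.

\begin{prop}\label{prop:rep}
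For all $L$ and all $\gamma,\delta\in(0,1)$, there is an $m$ such that $\omega^*(\cL^\triangle)\le1-\gamma$ implies $\omega^*(\cL_m^\triangle)\le\delta$.
\end{prop}
The proof is given in Appendix \ref{app:rep}.

\medskip\noindent{\bf Step 2: The long code test.}
We use H\aa stad's test \cite{Has01} with operator--valued Fourier coefficients, as in \cite{V16}. The difference is that we decode a strategy for all three players. Fix a rational $\theta\in(0,1/4]$ and sample $(U,V)$ from $\cL_m$. Let $f$ and $g$ be uniformly random $\pm1$--valued functions on the answers to $V$ and $U$, respectively, and let $s$ be a uniformly random sign. Let $\xi$ be a $\pm1$--valued function on the answers to $U$ whose values are independently $-1$ with probability $\theta$. Put
$$ h=s\cdot g\cdot(f\circ\pi_{UV})\cdot\xi, $$
and let $\cA$ be the order--$3$ tensor of the trilinear form $\E[\,s\,x_{V,f}\,y_{U,g}\,z_{U,h}\,]$.

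For any fixed answer $b$ to $U$, the sign $f(\pi_{UV}(b))g(b)h(b)=s\,\xi(b)$ is determined by the three indices and equals $s$ with probability $1-\theta$. Hence $1-2\theta\le\|\cA\|_1\le1$. If $\omega(\cL_m)=1$, then evaluating each function at the answer given by a perfect strategy shows that $\opt(\cA)\ge1-2\theta$.

\begin{prop}\label{prop:decode}
Suppose that $\opt^*(\cA)>\delta$ and $(1-2\theta)^\ell\le\delta/2$, where $\ell\ge1$. Then $\omega^*(\cL_m^\triangle)\ge(\delta/4)^4/\ell^2$.
\end{prop}
\begin{proof}
Choose Hermitian contractions and a unit vector $\psi$ with
$$ \E\big[s\,\langle X_{V,f}\otimes Y_{U,g}\otimes Z_{U,h}\rangle\big]>\delta, $$
where $\langle\cdot\rangle$ denotes expectation in $\psi$. Let $\hat X_{V,\alpha}=\E_f[X_{V,f}\prod_{a\in\alpha}f(a)]$, and define $\hat Y_{U,\beta}$ and $\hat Z_{U,\beta}$ likewise. By Parseval's identity, $\sum_\alpha\hat X_{V,\alpha}^2\preceq I$, and the same holds for $\hat Y$ and $\hat Z$. Let $\beta^\downarrow$ be the set of answers to $V$ that have an odd number of preimages in $\beta$ under $\pi_{UV}$. Averaging over $f,g,s,\xi$ gives
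$$ \E_{U,V}\sum_{|\beta|\text{ odd}}(1-2\theta)^{|\beta|}\big\langle\hat X_{V,\beta^\downarrow}\otimes\hat Y_{U,\beta}\otimes\hat Z_{U,\beta}\big\rangle>\delta. $$
Each expectation is at most $\|\hat Y_{U,\beta}\psi\|\,\|\hat Z_{U,\beta}\psi\|$ in absolute value. Hence the terms with $|\beta|>\ell$ contribute at most $\delta/2$.

Fix $V$ and $\alpha$. Let $\sum'$ denote summation over the $\beta$ of odd size at most $\ell$ with $\beta^\downarrow=\alpha$, and define
\begin{gather*}
M=\hat X_{V,\alpha}\otimes\E_{U|V}{\sum}'(1-2\theta)^{|\beta|}\,\hat Y_{U,\beta}\otimes\hat Z_{U,\beta},\\
x=|\hat X_{V,\alpha}|,\qquad y=\Big(\E_{U|V}{\sum}'\hat Y_{U,\beta}^2\Big)^{1/2},\qquad z=\Big(\E_{U|V}{\sum}'\hat Z_{U,\beta}^2\Big)^{1/2}.
\end{gather*}
Thus $\E_V\sum_\alpha\langle M\rangle\ge\delta/2$. The psd operators $x,y,z$ act on different systems and so commute. Each of $\sum_\alpha x^2$, $\sum_\alpha y^2$ and $\sum_\alpha z^2$ is at most $I$. For every vector $\phi$, the Cauchy--Schwarz inequality gives both
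$$ |\phi^*M\psi|\le\|xy\phi\|\,\|z\psi\|\qquad\text{and}\qquad|\phi^*M\psi|\le\|xz\phi\|\,\|y\psi\|. $$
Let $\Pi$ project onto the joint eigenspaces on which $y\le z$. Apply the first bound to $\phi=\Pi\psi$ and the second to $\phi=(I-\Pi)\psi$. Since $\min(y,z)^2\preceq yz$, we obtain
$$ |\langle M\rangle|\le\langle x^2yz\rangle^{1/2}\big(\|y\psi\|+\|z\psi\|\big). $$
Two more applications of the Cauchy--Schwarz inequality yield
\begin{equation}\label{eq:three}
\frac\delta2\le2\Big(\E_V\sum_\alpha\langle x^2yz\rangle\Big)^{1/2}\le2\Big(\E_V\sum_\alpha\langle x^2y^2z^2\rangle\Big)^{1/4}.
\end{equation}

Now let the players of $\cL_m^\triangle$ measure $\psi$ with $\{\hat X_{V,\alpha}^2\}$, $\{\hat Y_{U,\beta}^2\}$ and $\{\hat Z_{U',\beta'}^2\}$, each completed by a dummy outcome. Each player answers with a uniformly random element of the set obtained, or arbitrarily if there is none. By (\ref{eq:three}), with probability at least $(\delta/4)^4$, the sets $\beta$ and $\beta'$ have odd size at most $\ell$ and satisfy $\beta^\downarrow=(\beta')^\downarrow=\alpha$. In that event, $\alpha$ is non--empty and each of its elements has a preimage in both $\beta$ and $\beta'$. The players then win with probability at least $1/\ell^2$.
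\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:hard}]
Choose a rational $\theta\in(0,\min(\epsilon/2,1/4)]$, put $\delta=\epsilon/2$, and choose $\ell$ as in Proposition \ref{prop:decode}. Let $\cL$ be an instance given by the PCP theorem. If $\omega(\cL)\le1-\gamma_0$, then $\omega^*(\cL^\triangle)\le1-\gamma_0/15$ by Proposition \ref{prop:base}. By Proposition \ref{prop:rep}, there is a constant $m$ for which $\omega^*(\cL_m^\triangle)<(\delta/4)^4/\ell^2$, and then $\opt^*(\cA)\le\epsilon/2$. If $\omega(\cL)=1$, then $\opt(\cA)\ge1-\epsilon$. As $m$ and the answer sets have constant size, $\cA$ can be computed in polynomial time. Dividing by $\|\cA\|_1\in[1/2,1]$ gives the required gap for tensors of order three.

Finally, as in \cite{HS12}, append $d-3$ modes of dimension one and pass to $\mathcal B=\mathrm{sym}(\cA)/d!$. Then $\|\mathcal B\|_1=1$. Using the concatenation of an optimal solution in every mode shows that $\opt(\mathcal B)\ge\opt(\cA)$. Each of the $d!$ non--zero blocks of $\mathcal B$ contributes at most $\opt^*(\cA)/d!$, so $\opt^*(\mathcal B)\le\opt^*(\cA)$.
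\end{proof}

\section{Conclusion}\label{sec:concl}
We have shown that observables on which three symmetric systems nearly agree can be replaced by classical random variables, at the cost of a constant factor in the error. As a result, any classical soundness analysis in the high--acceptance regime transfers to three entangled players, and the entangled bias of XOR games is NP--hard to approximate within any constant factor. Our argument relies on the third system, and it does not give NP--hardness for two--player games. It also uses finite dimension when discarding the pairs of equal leaves in Proposition \ref{prop:census}. It would be interesting to extend Theorem \ref{thm:round} to commuting--operator strategies and to determine its best constant.

\section*{Appendix}
\appendix
\section{Proof of Proposition \ref{prop:rep}}\label{app:rep}
The proof follows the usual plan of conditioning on winning a few coordinates \cite{FK00,KV11,BVY22}. We first bound the increments of the square root of an operator martingale. We recall the use of resolvents for this kind of purpose from the recent proof of parallel repetition for two entangled players \cite{OAI26}.

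\begin{prop}\label{prop:sqrt}
Let $X_0,\ldots,X_n$ be a martingale of matrices with $0\preceq X_t\preceq I$, and let $\psi$ be a unit vector. Then
$$ \sum_{t<n}\E\big\|(X_{t+1}^{1/2}-X_t^{1/2})\psi\big\|^2\le2. $$
\end{prop}
\begin{proof}
For $r>0$, put $G_t=(X_t+rI)^{-1}$, $K_t=X_tG_t=I-rG_t$ and $D=X_{t+1}-X_t$. The resolvent identity gives
$$ G_{t+1}-G_t=-G_{t+1}DG_t=-G_tDG_t+G_tDG_{t+1}DG_t. $$
Let $\E_t$ denote conditional expectation at time $t$. Using $rG_{t+1}\preceq I$ and $\E_tD=0$, we find
$$ \E_t(K_{t+1}-K_t)^2\preceq r\,\E_t[G_tDG_{t+1}DG_t]=K_t-\E_tK_{t+1}. $$
Now, $0\preceq K_t\preceq I$ and $X_t/r-I/r^2\preceq K_t\preceq X_t/r$. Summing over $t$ therefore gives
$$ \sum_{t<n}\E\|(K_{t+1}-K_t)\psi\|^2\le\psi^*\,\E[K_0-K_n]\,\psi\le\min(1,r^{-2}). $$
Since $X_t^{1/2}=\pi^{-1}\int_0^\infty K_t\,r^{-1/2}dr$, Minkowski's inequality bounds the square root of the sum in the statement by $\pi^{-1}\int_0^\infty\min(1,1/r)\,r^{-1/2}dr=4/\pi<\sqrt2$.
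\end{proof}

Suppose now that a strategy wins $\cL_m^\triangle$ with probability greater than $\delta$. We may assume that its state is a unit vector $\psi$, and we write $\langle\cdot\rangle$ for expectation in $\psi$. Let $\cF_t$ be the information $(i_j,v_j,u_j,u'_j)_{j\le t}$, where $u_j'$ is the entry of $U'$ in position $i_j$.

\medskip\noindent{\bf Step 1: Choosing the coordinates.}
Let $W_j$ be the event that the answers are consistent in position $i_j$, and put $q_c=\Pr(W_1\cap\cdots\cap W_c)$. Then $q_0=1$ and $q_c\ge\delta$ for all $c$. Fix $c_0$ with $(1-\gamma/2)^{c_0}<\delta$ and assume that $m\ge2c_0$. There is a $c<c_0$ such that
\begin{equation}\label{eq:cond}
q_{c+1}\ge(1-\gamma/2)\,q_c.
\end{equation}
The players do not see the order of the positions. Hence $\Pr(W_1\cap\cdots\cap W_c\cap W_{t+1})=q_{c+1}$ whenever $c\le t<m$.

\medskip\noindent{\bf Step 2: Decoupling the players.}
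Let $A,B,C$ be psd contractions on the three systems that are functions of $(V,\cF_t)$, $(U,\cF_t)$ and $(U',\cF_t)$, respectively. Let $A_t,B_t,C_t$ be their conditional expectations given $\cF_t$. We claim that
\begin{equation}\label{eq:decouple}
\big|\E\langle A\otimes B\otimes C\rangle-\E\langle A_t\otimes B_t\otimes C_t\rangle\big|\le2/\sqrt m.
\end{equation}
Condition on $\cF_t$. The remaining entries of $U$ are i.i.d., and they are independent of the set $T=\{i_{t+1},\ldots,i_m\}$. Let $B\psi=\sum_S\psi_S$ be the orthogonal (Hoeffding) decomposition with respect to these entries. Conditioning on $T$ and on the entries of $U$ in $T$ retains the terms with $S\subseteq T$. A non--empty $S$ is contained in $T$ with probability at most $1/m$. Given $T$ and these entries, $V$ is independent of $U$. Jensen's inequality thus gives
$$ \E\big\|(\E[B\mid V,\cF_t]-B_t)\psi\big\|^2\le1/m, $$
and the same holds for $C$. Given $(V,\cF_t)$, the questions $U$ and $U'$ are independent. We may therefore replace $B$ and $C$ by their conditional expectations given $(V,\cF_t)$, and then by $B_t$ and $C_t$ at a cost of $1/\sqrt m$ each. Averaging $A$ over $V$ proves (\ref{eq:decouple}).

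\medskip\noindent{\bf Step 3: Extracting a strategy for $\cL^\triangle$.}
For $s\in[L]^c$, let $A^s,B^s,C^s$ be the players' measurement operators for the event that their answers in positions $i_1,\ldots,i_c$ form the string $s$. For the last two players, the answers are first projected by $\pi_{u_jv_j}$ and $\pi_{u'_jv_j}$. For $t\ge c$, the conditional expectations $A_t^s,B_t^s,C_t^s$ are martingales.

Choose $t$ uniformly from $\{c,\ldots,m-1\}$ and put
$$ \phi_t^s=\big((A_t^s)^{1/2}\otimes(B_t^s)^{1/2}\otimes(C_t^s)^{1/2}\big)\psi. $$
By Proposition \ref{prop:sqrt} and (\ref{eq:decouple}),
\begin{equation}\label{eq:close}
\E\|\phi_{t+1}^s-\phi_t^s\|\le3\sqrt{\frac2{m-c}},\qquad \E\sum_s\|\phi_t^s\|^2\le q_c+\frac{2L^c}{\sqrt m}.
\end{equation}

Split $A_{t+1}^s=\sum_aA_{t+1}^{s,a}$ according to the answer $a$ in position $i_{t+1}$. Split $B_{t+1}^s$ and $C_{t+1}^s$ in the same way, using the unprojected answers. Define
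$$ \tilde A^a=(A_{t+1}^s)^{-1/2}A_{t+1}^{s,a}(A_{t+1}^s)^{-1/2}, $$
with the inverse taken on the support, and complete these operators to a measurement on the kernel. Define $\tilde B^b$ and $\tilde C^{b'}$ likewise.

Once $t$, $\cF_t$, $i_{t+1}$ and $s$ are fixed, so is $\phi_t^s$. The three measurements then depend only on $v_{t+1}$, $u_{t+1}$ and $u'_{t+1}$, respectively, and these questions are distributed as in $\cL^\triangle$. Let $\Pi^s$ be the sum of $\tilde A^a\otimes\tilde B^b\otimes\tilde C^{b'}$ over the winning answers. Then $0\preceq\Pi^s\preceq I$, and the hypothesis $\omega^*(\cL^\triangle)\le1-\gamma$ gives
$$ \E\big[(\phi_t^s)^*\Pi^s\phi_t^s\big]\le(1-\gamma)\,\E\|\phi_t^s\|^2. $$
On the other hand, applying (\ref{eq:decouple}) at time $t+1$ to each of the $L^{c+1}$ strings of projected answers gives
$$ q_{c+1}\le\E\sum_s(\phi_{t+1}^s)^*\Pi^s\phi_{t+1}^s+\frac{2L^{c+1}}{\sqrt m}. $$
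Replacing $\phi_{t+1}^s$ by $\phi_t^s$ changes each term by at most $2\|\phi_{t+1}^s-\phi_t^s\|$. Using (\ref{eq:close}) and $m-c\ge m/2$, we conclude that
$$ q_{c+1}\le(1-\gamma)q_c+16L^{c_0}/\sqrt m. $$
Together with (\ref{eq:cond}), this yields $\gamma\delta/2\le16L^{c_0}/\sqrt m$, which is false once $m$ is large in terms of $L$, $\gamma$ and $\delta$. This proves Proposition \ref{prop:rep}.\hfill$\square$

\end{document}
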